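\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}

\newcommand\ad{\mathbb{A}}
\newcommand\F{\mathbb{F}}
\newcommand\C{\mathbb{C}}
\newcommand\B{\mathcal{B}}
\newcommand\oink{\mathcal{O}}
\newcommand\GL{\mathrm{GL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\Ind{\mathrm{Ind}}
\newcommand\diag{\mathrm{diag}}
\newcommand\bG{\mathbf{G}}
\newcommand\bP{\mathbf{P}}

\title{Non-uniform Ramanujan complexes via unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the values of $d$ for which the Bruhat-Tits building of $\PGL_d$ has a non-compact Ramanujan quotient of finite volume. For $d=3$ we give an explicit infinite tower of such quotients over every local field of positive characteristic. For $d\geq4$ we prove that there are none. In fact, among simple groups of rank at least two, only those with a building of type $\tilde A_2$ can have one. The construction rests on a case of the Ramanujan conjecture for the quasi-split group $\mathrm{U}(3)$ over a function field that requires no genericity hypothesis.
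\end{abstract}

\section{Introduction}\label{intro}

Ramanujan graphs were introduced in 1988 by A. Lubotzky, R. Phillips and P. Sarnak, who obtained them as quotients of the Bruhat-Tits tree by uniform arithmetic lattices \cite{LPS}. In positive characteristic there are also non-uniform lattices, whose quotients are infinite weighted graphs of finite volume. M. Morgenstern proved that congruence subgroups of $\PGL_2(\F_q[t])$ give quotients with the same optimal spectral bound, which he called Ramanujan diagrams \cite{Morgenstern}. The uniform theory was later extended to the building $\B_d$ of $\PGL_d(k)$, where $k=\F_q((1/t))$, and finite Ramanujan complexes are known for every $d$ \cite{CSZ}, \cite{Li}, \cite{LSV}. B. Samuels took up the question of whether Morgenstern's diagrams have a similar extension. She found that the natural candidates fail \cite{Samuels}:
\begin{quote}
\textbf{Theorem S:} If $d\geq3$ and $\Gamma$ has finite index in $\PGL_d(\F_q[t])$, then $\Gamma\backslash\B_d$ is not Ramanujan.
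\end{quote}
S. Hong and S. Kwon exhibited the offending part of the spectrum for $\PGL_3(\F_q[t])$ \cite{HK}, and O. Sela, M. Schaps and U. Vishne described the quotient by $\PGL_d(\F_q[t])$ for all $d$ \cite{SSV}. These works concern a single commensurability class of lattices. To our knowledge, no non-uniform Ramanujan quotient of an irreducible building of dimension at least two has been found, and their existence has not been decided for any $d\geq3$.

Here we decide it for every $d$. Let $G$ be the group of points of an adjoint absolutely simple group over a non-archimedean local field, let $\B$ be its building, and let $\Gamma\subseteq G$ be a lattice. We say that $\Gamma\backslash\B$ is \emph{Ramanujan} if every irreducible unitary representation of $G$ that is weakly contained in $L^2(\Gamma\backslash G)$, and has a non-zero Iwahori-fixed vector, is one-dimensional or tempered. We say that it is \emph{vertex-Ramanujan} if this holds for the spherical representations, i.e., those with a non-zero vector fixed by the stabilizer of a given special vertex. For $\PGL_d$, the second notion is the one in Theorem \textbf{S}. It says that the non-trivial joint spectrum of the colored adjacency operators $A_1,\dots,A_{d-1}$ on the weighted quotient, including the continuous spectrum, is contained in their joint spectrum on $\B_d$. We prove existence for the stronger notion and non-existence for the weaker one.

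Let $J_n$ be the $n\times n$ matrix with ones on the antidiagonal and zeros elsewhere.

\begin{thm}\label{th1}
Let $q$ be any prime power and $k=\F_q((1/t))$. Assume that $N\in\F_q[t+t^{-1}]$ does not vanish at $t=1$. Let $\Gamma(N)$ be the image in $\PGL_3(k)$ of the group
$$\Big\{g\in\GL_3\big(\F_q[t,t^{-1}]\big)\ \Big|\ g(t^{-1})^{\mathrm{T}}J_3\,g(t)=J_3,\quad g\equiv1\ (\mathrm{mod}\ N)\Big\}.$$
Then $\Gamma(N)$ is a non-uniform lattice, and $\Gamma(N)\backslash\B_3$ is Ramanujan.
\end{thm}

The next result shows that both the dimension and the type of lattice are forced. It applies to all lattices, whether or not they are congruence subgroups, and it contains Theorem \textbf{S}.

\begin{thm}\label{th2}
Let $G$ be as above, over a non-archimedean local field $k$, and of rank at least $2$. Assume that $\Gamma\backslash\B$ is vertex-Ramanujan for some non-uniform lattice $\Gamma$. Then $k$ has positive characteristic and $G\cong\PGL_3(D)$ for a central division $k$-algebra $D$, so that $\B$ has type $\tilde A_2$. If $D=k$, then $\Gamma$ is an arithmetic subgroup of a quasi-split projective unitary group in three variables over a global function field.
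\end{thm}

Together with Morgenstern's result, these theorems show that the building of $\PGL_d(k)$, for $d\geq2$, has a non-uniform Ramanujan quotient if and only if $k$ has positive characteristic and $d\leq3$. We do not decide whether a non-commutative algebra $D$ can occur in Theorem \ref{th2}.

The continuous spectrum of the lattices in Theorem \ref{th1} is tempered for a simple reason: their only proper rational parabolic subgroups are Borel subgroups. The difficulty lies in the discrete spectrum, since unitary groups in three variables have non-tempered discrete representations of infinite dimension. A condition at one ramified place removes all of them:

\begin{thm}\label{th3}
Let $E/K$ be a separable quadratic extension of global function fields, and let $H$ be the corresponding quasi-split unitary group in three variables. Let $\pi$ be an irreducible subrepresentation of $L^2\big(H(K)\backslash H(\ad_K)\big)$ that is not one-dimensional. Assume that $\pi_{v_0}$ has a non-zero Iwahori-fixed vector at some place $v_0$ that ramifies in $E$. Then $\pi_v$ is tempered at every place $v$ at which both $E/K$ and $\pi$ are unramified.
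\end{thm}

The idea of imposing a condition at a ramified place is due to S. Evra and O. Parzanchevski, who proved a result of this kind for definite unitary groups over $\mathbb{Q}$ \cite{EP}. See also \cite{EFMP}, and \cite{DMZ} for uniform complexes of higher rank. Their proof uses Rogawski's classification \cite{Rogawski}, which is a theorem about number fields. Over function fields, L. Lomel\'{\i} proved the Ramanujan conjecture for globally generic representations of unitary groups \cite{Lomeli}. The results in \cite{ST}, \cite{CH} and \cite{OAI} concern split groups, or assume a generic or supercuspidal local component, while we must control every representation of a given level.

As in \cite{CH}, we begin by comparing the weights of V. Lafforgue's parameters with the local unitary dual. This attaches a Hecke character to a non-tempered cusp form, but leaves its restriction to $K$ undetermined between two possibilities. The ramified place excludes only one of them. We exclude the other by passing to a residue of an Eisenstein series on $\mathrm{U}(5)$, and showing that it violates an inequality for the neighbor operator at an inert place (\S\ref{neighbors}). The proof works in all positive characteristics, including $2$.

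\section{Unitary groups and Satake parameters}\label{prelim}

In this section we fix notations and state the known results that we need. Let $K$ be a global function field and let $E/K$ be a separable quadratic extension, with conjugation $x\mapsto\bar x$. Let $\omega$ be the quadratic character of $\ad_K^*/K^*$ attached to $E$. Every Hecke character of $E$ can be written uniquely as $\chi=\mu|\cdot|^a$, with $\mu$ unitary and $a\in\mathbb{R}$. We write $\chi|_K$ for its restriction to $\ad_K^*$, and $\chi(w)$ for its value on a uniformizer at a place $w$ where it is unramified. For local or global characters we set $\chi^*(x)=\chi(\bar x)^{-1}$.

Let $H_n$ be the unitary $K$-group defined by $\bar g^{\mathrm{T}}J_ng=J_n$. It is quasi-split, and its center $H_1$ is anisotropic. For a character $\theta$ of $H_1$, local or global, we set $\theta_E(x)=\theta(x/\bar x)$. Let $I(\chi,\theta)$ be the representation of $H_3$ induced from the character
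$$\diag(x,u,\bar x^{-1})\mapsto\chi(x)\theta(u)$$
of the upper triangular Borel subgroup. Induction is always normalized.

An irreducible subrepresentation $\pi$ of $L^2\big(H_3(K)\backslash H_3(\ad_K)\big)$ is called \emph{discrete}. A place $v$ of $K$ is \emph{good} for $\pi$ if it is unramified in $E$ and $\pi_v$ has a non-zero $H_3(\oink_v)$-fixed vector. For a place $w$ of $E$ over a good place $v$, we define a multiset $t_w(\pi)$ of three complex numbers as follows:
\begin{enumerate}
\item If $v$ splits, then $H_3(K_v)\cong\GL_3(E_w)$, and $t_w(\pi)$ is the Satake parameter of $\pi_v$.
\item If $v$ is inert, then $\pi_v$ is a subquotient of $I(\xi,1)$ for an unramified character $\xi$ of $E_w^*$, and $t_w(\pi)=\{\xi(w),1,\xi(w)^{-1}\}$.
\end{enumerate}
In both cases, $\pi_v$ is tempered if and only if $t_w(\pi)$ lies on the unit circle.

\begin{prop}\label{tadic}\cite{Tadic}.
Let $k$ be a non-archimedean local field. An irreducible unitary representation of $\GL_3(k)$ that is not tempered is one of the following, where $\xi$ and $\xi'$ are unitary characters of $k^*$:
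$$\xi\circ\det,\qquad \Ind\big((\xi\circ{\det}_2)\otimes\xi'\big),\qquad
\Ind\big(\xi|\cdot|^a\otimes\xi|\cdot|^{-a}\otimes\xi'\big)\ \textnormal{ with }0<a<\tfrac12.$$
\end{prop}

We use two consequences. First, a representation in this list has an Iwahori-fixed vector only if its characters are unramified, and then it is spherical. Hence, a vertex-Ramanujan quotient of $\B_3$ is Ramanujan. Second, if the residue field has $q$ elements, a unitary spherical representation that is neither tempered nor a character has a Satake parameter of the form
\begin{equation}\label{shape}
\{zq^{-a},z',zq^{a}\},\qquad |z|=|z'|=1,\qquad 0<a\leq\tfrac12.
\end{equation}

\begin{lem}\label{onedim}
If $\pi$ is discrete and $\pi_v$ is a character at some split place $v$, then $\pi$ is one-dimensional.
\end{lem}

\begin{proof}
Let $H'$ be the derived group of $H_3$. A smooth vector $f\in\pi$ is right invariant under $H'(K_v)$. This subgroup is normal in $H_3(\ad_K)$, so $f$ is left invariant under $H'(K)H'(K_v)$. The latter is dense in $H'(\ad_K)$ by strong approximation \cite{Prasad}. Therefore $H_3(\ad_K)$ acts on $\pi$ through an abelian quotient.
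\end{proof}

Fix a prime $\ell$ different from the characteristic and an isomorphism $\overline{\mathbb{Q}}_\ell\cong\C$. We identify one-dimensional Galois representations with Hecke characters by class field theory.

\begin{prop}\label{galois}\cite{VL}, \cite{GL}, \cite{LL}.
Let $\pi$ be a cuspidal representation of $H_3(\ad_K)$. There is a semisimple three-dimensional $\ell$-adic representation $r$ of the absolute Galois group of $E$ with the following properties:
\begin{enumerate}
\item The conjugate of $r$ under $\mathrm{Gal}(E/K)$ is isomorphic to the dual of $r$.
\item If $w$ lies over a good place, then $r$ is unramified at $w$, with Frobenius eigenvalues $t_w(\pi)$.
\item If $w$ is the only place over $v$, and $\pi_v$ is a subquotient of $I(\xi,\theta)$, then the restriction of $r$ to the Weil group of $E_w$ has semisimplification $\xi\oplus\theta_E\oplus\xi^*$.
\item For each irreducible constituent of $r$ there is a real number $a$, its exponent, such that its Frobenius eigenvalues at every unramified place $w$ have absolute value $q_w^{-a}$, where $q_w$ is the size of the residue field.
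\end{enumerate}
\end{prop}

Here $r$ is the restriction to $E$ of a parameter with values in $\GL_3\rtimes\mathrm{Gal}(E/K)$ attached to $\pi$ in \cite[\S12]{VL}, which gives (1) and (2). Property (3) is local-global compatibility up to semisimplification, together with the compatibility of local parameters with parabolic induction and with class field theory for tori. See \cite{GL}, including its section on non-split groups, or \cite[Th.I.9.6]{FS} and \cite{LiHuerta}. Property (4) follows from \cite[Th.VII.6]{LL}, after twisting the constituent so that its determinant has finite order.

\section{Neighbors of hermitian lattices}\label{neighbors}

In this section, $F$ is a non-archimedean local field with $q$ elements in its residue field and uniformizer $\varpi$, and $F'/F$ is the unramified quadratic extension, with absolute value normalized by $|\varpi|=q^{-2}$. Let $H$ be the unitary group of $J_5$ for $F'/F$. For real $s_1$ and $s_2$, let $\sigma(s_1,s_2)$ be the spherical subquotient of the representation of $H$ induced from
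$$\diag(x_1,x_2,u,\bar x_2^{-1},\bar x_1^{-1})\mapsto|x_1|^{s_1}|x_2|^{s_2}.$$
The trivial representation is $\sigma(2,1)$. Set
$$\tau(s_1,s_2)=q^{2s_1}+q^{-2s_1}+q^{2s_2}+q^{-2s_2}.$$

\begin{prop}\label{local}
If $\sigma(s_1,s_2)$ is unitarizable and non-trivial, then $\tau(s_1,s_2)\leq\tau(1,0)$. In particular, $\sigma(1+a,a)$ is not unitarizable for $0<a<1$.
\end{prop}

The proof follows Garland's method \cite{Garland}, which bounds a global operator by means of the spectra of links. The vertices of the building of $H$ are the lattices $L\subseteq F'^5$ with $\varpi L^\vee\subseteq L\subseteq L^\vee$, where $L^\vee$ is the dual lattice. Such a vertex has type $i\in\{0,1,2\}$ if $L^\vee/L$ has length $2i$. Adjacency is given by inclusion. The group $H$ preserves types and is transitive on chambers. The links are as follows:
\begin{enumerate}
\item[(0)] The neighbors of a vertex $L$ of type $0$ correspond to the non-zero totally isotropic subspaces of the five-dimensional hermitian space $L/\varpi L$. They form a generalized quadrangle of order $(q^2,q^3)$, and $(q^2+1)(q^5+1)$ of them have type $1$.
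\item[(1)] The link of a vertex of type $1$ is a complete bipartite graph, with $q+1$ vertices of type $0$.
\item[(2)] The neighbors of a vertex $L$ of type $2$ correspond to the non-zero totally isotropic subspaces of the four-dimensional space $L^\vee/L$. They form a generalized quadrangle of order $(q^2,q)$.
\end{enumerate}
The incidence matrix of a generalized quadrangle of order $(m,n)$ has singular values $\sqrt{(m+1)(n+1)}$, $\sqrt{m+n}$ and $0$, and the first one comes only from the constant functions \cite[\S1.2]{PT}. For the links of types $0$ and $2$, the squared ratio of the second value to the first is, respectively,
$$\kappa_0=\frac{q^2+q^3}{(q^2+1)(q^3+1)},\qquad\kappa_2=\frac q{q^2+1}.$$

Fix a chamber $L_0\supseteq L_1\supseteq L_2$, where $L_0$ is the standard lattice. Let $C_i$ be the stabilizer of $L_i$. In any unitary representation of $H$, let $p_i$ be the orthogonal projection onto the $C_i$-fixed vectors.

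\begin{lem}\label{link}
Let $\{i,j,l\}=\{0,1,2\}$ with $i\neq1$. Assume that $f$ is fixed by $C_i\cap C_j$, that $f'$ is fixed by $C_i\cap C_l$, and that $p_if=p_if'=0$. Then $|\langle f,f'\rangle|^2\leq\kappa_i\|f\|^2\|f'\|^2$.
\end{lem}

\begin{proof}
For $h\in C_i$, the rules $hL_j\mapsto hf$ and $hL_l\mapsto hf'$ define vector valued functions on the two sides of the link of $L_i$. Each has mean zero and constant norm. Since $C_i$ is transitive on the edges of the link, the inner product of the values at the two ends of any edge is $\langle f,f'\rangle$. The inequality follows by averaging over the edges and using the bound for the second singular value.
\end{proof}

\paragraph{Proof of Proposition \ref{local}.}
Write $\tau=\tau(s_1,s_2)$. Let $u$ be a unit vector spanning the $C_0$-fixed line, and set
$$u_1=p_1u,\qquad u_2=p_2u,\qquad x=\|u_1\|^2,\qquad y=\|u_2\|^2.$$
Then $\langle u,u_1\rangle=x$ and $\langle u,u_2\rangle=y$, so that $p_0u_1=xu$ and $p_0u_2=yu$. We have $y<1$, since $C_0$ and $C_2$ generate $H$.

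As the link of $L_1$ is complete bipartite, $C_1\cap C_2$ is transitive on its vertices of type $0$. Hence $u_1$ is also the average of $u$ over $C_1\cap C_2$. It follows that $p_2u_1=u_2$ and $\langle u_1,u_2\rangle=y$.

Apply Lemma \ref{link} with $i=2$ to $u-u_2$ and $u_1-u_2$. Their squared norms are $1-y$ and $x-y$, and their inner product is $x-y$. Therefore
$$0\leq\vartheta:=\frac{x-y}{1-y}\leq\kappa_2.$$
In particular $x<1$. Now apply the lemma with $i=0$ to $u_1-xu$ and $u_2-yu$. Their squared norms are $x(1-x)$ and $y(1-y)$, and their inner product is $y(1-x)$. We obtain $y(1-x)\leq\kappa_0x(1-y)$. Since $y(1-x)/(1-y)=x-\vartheta$, this reads $x-\vartheta\leq\kappa_0x$. We conclude that
\begin{equation}\label{upper}
x\leq\frac{\kappa_2}{1-\kappa_0}=\frac{q(q^3+1)}{q^5+1}.
\end{equation}

It remains to compute $x$. Let $g=\diag(\varpi,1,1,1,\varpi^{-1})$. By the Cartan decomposition, the orbit $C_0gL_0$ consists of the self-dual lattices $L$ for which $L_0/(L\cap L_0)$ has length one. For such a lattice, $L\cap L_0$ is a neighbor of $L_0$ of type $1$, and each neighbor of type $1$ arises from $q$ lattices $L$. The orbit has therefore $n=q(q^2+1)(q^5+1)$ elements.

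Let $\lambda=n\langle gu,u\rangle$ be the eigenvalue on $u$ of the operator defined by $C_0gC_0$. The only dominant cocharacter smaller than $(1,0)$ is $(0,0)$. By the triangular form of the Satake isomorphism \cite[\S4.2]{Cartier}, we have $\lambda=q^4\tau+c$ for a constant $c$. The trivial representation has $\lambda=n$, which gives $c=(q-1)(q^2+1)$. Averaging over the $q+1$ self-dual lattices containing $L_1$, we get
$$x=\langle p_1u,u\rangle=\frac{1+q\lambda/n}{q+1}=\frac{q^4\tau+(q^2+1)(q^5+q)}{(q+1)(q^2+1)(q^5+1)}.$$
Now (\ref{upper}) becomes $q^4\tau\leq q^2(q^2+1)^2$, i.e., $\tau\leq q^2+2+q^{-2}=\tau(1,0)$. The last statement holds because $\tau(1,0)<\tau(1+a,a)<\tau(2,1)$ for $0<a<1$.
\qed

\begin{rmk}
The inequality depends on the signs of the Satake parameters, and not only on their absolute values. If $q^{2s_1}$ and $q^{2s_2}$ are replaced by $-q^3$ and $-q$, the same formula gives $x=0$, which is compatible with (\ref{upper}). This is why it can tell apart the two characters that appear in the next section.
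\end{rmk}

\section{The discrete spectrum}\label{discrete}

We return to the notations of \S\ref{prelim}. We use the theory of Eisenstein series as given in \cite{MW}, which includes function fields. The device of excluding a pole because a local component of the residue would not be unitary is due to H. Kim \cite{Kim}.

\begin{prop}\label{sign}
Let $\pi$ be a cuspidal representation of $H_3(\ad_K)$. Assume that there are Hecke characters $\chi=\mu|\cdot|^a$ and $\eta$ of $E$, with $\mu$ and $\eta$ unitary and $a>0$, such that
$$t_w(\pi)=\{\chi(w),\eta(w),\chi^*(w)\}$$
for almost all $w$. Then $\mu|_K=\omega$.
\end{prop}

\begin{proof}
Since $H_3$ is isotropic, a cuspidal representation is not one-dimensional. By Lemma \ref{onedim}, the parameter $t_w(\pi)$ has the form (\ref{shape}) at almost all split places. Hence $a\leq\frac12$, and $\mu(w)=\mu^*(w)$ at those places. They have Dirichlet density one among the places of $E$, so $\mu=\mu^*$. This means that $\mu|_K$ is trivial on norms from $E$. By class field theory, $\mu|_K$ is either $\omega$ or $1$. We assume $\mu|_K=1$ and derive a contradiction.

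By Hilbert's Theorem 90, we have $\mu=\nu_E$ for a character $\nu$ of $H_1(K)\backslash H_1(\ad_K)$. Twisting $\pi$ by $\nu^{-1}\circ\det$ multiplies $t_w(\pi)$ by $\mu(w)^{-1}$ at almost all places. We can therefore assume that
\begin{equation}\label{twisted}
t_w(\pi)=\{q_w^{-a},\eta(w),q_w^{a}\}
\end{equation}
outside a finite set $S$ of places of $K$, which we take to contain all the places that are not good.

The stabilizer $P$ of an isotropic line in $H_5$ has a Levi subgroup with rational points $E^*\times H_3(K)$. Consider the Eisenstein series attached to $\Ind_P^{H_5}(|\cdot|^s\otimes\pi)$, and let $M(s)$ be the intertwining operator in its constant term. By the Gindikin-Karpelevich formula \cite{Langlands}, on sections that are spherical outside $S$ the operator $M(s)$ is the product of the local operators $M_v(s)$, for $v\in S$, and the scalar
$$c(s)=\frac{L^S(s,\pi)\,L^S(2s,\omega)}{L^S(s+1,\pi)\,L^S(2s+1,\omega)}.$$
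Here $L^S(s,\pi)$ is the Euler product over $E$ defined by the parameters $t_w(\pi)$. By (\ref{twisted}),
$$L^S(s,\pi)=\zeta_E^S(s-a)\,L^S(s,\eta)\,\zeta^S_E(s+a).$$
At $s_0=1+a$, the factor $\zeta_E^S(s-a)$ in the numerator of $c(s)$ has a pole. Every other factor of $c(s)$ is an absolutely convergent Euler product there. Hence $c(s)$ has a pole at $s_0$.

For each $v\in S$, choose a holomorphic section supported on the open Bruhat cell, and given on the unipotent radical by the characteristic function of a compact open subgroup times a non-zero vector of $\pi_v$. The value at the identity of its image under $M_v(s)$ is a non-zero vector independent of $s$. The local operators thus do not cancel the pole, and the Eisenstein series has a pole at $s_0$.

Let $\varphi\neq0$ be its leading Laurent coefficient. The only cuspidal exponent of $\varphi$ is $-s_0<0$, so $\varphi$ is square integrable by Langlands' criterion \cite[I.4.11]{MW}. For $v\notin S$, it is $H_5(\oink_v)$-invariant, and it has the same Hecke eigenvalues as the spherical vector in $\Ind(|\cdot|^{s_0}\otimes\pi_v)$. The corresponding spherical function is then $h\mapsto\langle h\varphi,\varphi\rangle/\|\varphi\|^2$, which is positive definite.

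Take $v\notin S$ inert in $E$. By (\ref{twisted}) and induction in stages, this is the spherical function of $\sigma(1+a,a)$. That representation is therefore unitarizable, contrary to Proposition \ref{local}.
\end{proof}

\paragraph{Proof of Theorem \ref{th3}.}
Let $w_0$ be the place of $E$ over $v_0$. Since $\pi_{v_0}$ has an Iwahori-fixed vector, it is a subquotient of a principal series $I(\xi,\theta_0)$ whose inducing character is trivial on the Iwahori subgroup of the diagonal torus \cite{Borel}, \cite{Casselman}. This subgroup contains $\diag(x,1,\bar x^{-1})$ for every unit $x$ of $E_{w_0}$, so $\xi$ is unramified. The three characters
\begin{equation}\label{three}
\xi,\qquad(\theta_0)_E,\qquad\xi^*
\end{equation}
are therefore trivial on $\oink_{v_0}^*$. On the other hand, $\omega$ is not trivial on $\oink_{v_0}^*$, because $v_0$ ramifies. We have shown:
\begin{quote}
$(*)$ No Hecke character $\chi=\mu|\cdot|^a$ with $\mu|_K=\omega$ has one of the characters (\ref{three}) as its component at $w_0$.
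\end{quote}

Assume first that $\pi$ is cuspidal, and let $r$ be as in Proposition \ref{galois}. By property (1), the three exponents of $r$, counted according to dimension, form a multiset that is stable under negation. If they all vanish, then every $t_w(\pi)$ lies on the unit circle, as required. Otherwise, they are $a$, $0$ and $-a$ for some $a>0$. As they are distinct, $r$ is a sum of three characters, and (1) gives $r=\chi\oplus\eta\oplus\chi^*$ with $\chi=\mu|\cdot|^a$ and $\eta$ unitary. By (2) and Proposition \ref{sign} we have $\mu|_K=\omega$. By (3), the component $\chi_{w_0}$ is one of the characters (\ref{three}). This contradicts $(*)$.

Assume now that $\pi$ is not cuspidal. Since $H_3$ has $K$-rank one, $\pi$ is a quotient of some $I(\chi,\theta)$, where $\chi=\mu|\cdot|^a$, with $a>0$, is a pole of the intertwining operator \cite[Ch.V, VI]{MW}. The local operators converge absolutely for $a>0$. Hence, for a sufficiently large finite set $S$, the function
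$$\frac{L^S(s,\mu\theta_E^{-1})\,L^S(2s,\mu|_K\,\omega)}{L^S(s+1,\mu\theta_E^{-1})\,L^S(2s+1,\mu|_K\,\omega)}$$
has a pole at $s=a$. The denominator does not vanish there. It follows that either $a=1$, or $a=\frac12$ and $\mu|_K=\omega$. If $a=1$, the parameter $t_w(\pi)=\{\chi(w),\theta_E(w),\chi^*(w)\}$ at a good split place is neither on the unit circle nor of the form (\ref{shape}). The local component is then a character, and Lemma \ref{onedim} contradicts the hypothesis on $\pi$. In the second case, uniqueness of the cuspidal support of $\pi_{v_0}$ shows that $\chi_{w_0}$ is $\xi$ or $\xi^*$, which contradicts $(*)$. Thus $\pi$ is necessarily cuspidal.
\qed

\medskip

Now let $\infty$ be a place of $K$ that splits in $E$, and set $k=K_\infty$, so that $H_3(k)\cong\GL_3(k)$. For a compact open subgroup $C=\prod_{v\neq\infty}C_v$ of the adelic points of $H_3$ away from $\infty$, let $\tilde\Gamma_C=H_3(K)\cap C$, and let $\Gamma_C$ be its image in $\PGL_3(k)$.

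\begin{prop}\label{general}
The group $\Gamma_C$ is a non-uniform lattice in $\PGL_3(k)$. If $C_{v_0}$ contains an Iwahori subgroup for some place $v_0$ that ramifies in $E$, then $\Gamma_C\backslash\B_3$ is Ramanujan.
\end{prop}

\begin{proof}
The group $H_3$ is $K$-isotropic and has anisotropic center. By reduction theory \cite{Harder}, $\tilde\Gamma_C$ is a non-uniform lattice in $\GL_3(k)$ that meets the center $k^*$ in a cocompact subgroup. This gives the first statement. It also identifies $L^2\big(\Gamma_C\backslash\PGL_3(k)\big)$ with the space of $k^*$-invariant vectors in $L^2\big(\tilde\Gamma_C\backslash\GL_3(k)\big)$. The quotient $\tilde\Gamma_C\backslash\GL_3(k)$ is an open orbit in $H_3(K)\backslash H_3(\ad_K)/C$, so both spaces are subrepresentations of
$$\mathcal{H}=L^2\big(H_3(K)\backslash H_3(\ad_K)\big)^C.$$

Since $H_3$ has $K$-rank one, $L^2\big(H_3(K)\backslash H_3(\ad_K)\big)$ is the sum of its discrete part and of direct integrals of representations $I(\chi,\theta)$ with $\chi$ unitary \cite[Ch.VI]{MW}. At $\infty$, the latter are induced from unitary characters of a Borel subgroup of $\GL_3(k)$, so they are tempered. A discrete representation with a non-zero vector fixed by $C\times\GL_3(\oink_\infty)$ is one-dimensional or tempered at $\infty$, by Theorem \ref{th3}.

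The Satake parameters of tempered representations, together with those of unitary characters, form a compact set. This set therefore contains the joint spectrum of the spherical Hecke algebra of $\GL_3(k)$ on the spherical vectors of $\mathcal{H}$. Hence $\Gamma_C\backslash\B_3$ is vertex-Ramanujan, and it is Ramanujan by the first consequence of Proposition \ref{tadic}.
\end{proof}

\paragraph{Proof of Theorem \ref{th1}.}
Let $E=\F_q(t)$, with the involution $\bar t=t^{-1}$, and let $K=\F_q(t+t^{-1})$ be its fixed field. The pole $\infty$ of $t+t^{-1}$ splits into the places $t=0$ and $t=\infty$, and the second one identifies $K_\infty$ with $k$. The integral closure of $\F_q[t+t^{-1}]$ in $E$ is $\F_q[t,t^{-1}]$. Hence $\Gamma(N)=\Gamma_C$, where $C_v$ is the group of integral matrices in $H_3(K_v)$ that are congruent to $1$ modulo $N$.

The place $t=1$ has degree one and is fixed by the involution, so the place $v_0$ below it ramifies. By hypothesis $N$ is a unit at $v_0$, and $C_{v_0}$ is the group of all integral matrices in $H_3(K_{v_0})$. The upper unipotent elements of $H_3(K_{v_0})$ are the matrices
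$$\left(\begin{array}{ccc}1&x&y\\0&1&-\bar x\\0&0&1\end{array}\right),\qquad y+\bar y+x\bar x=0,$$
and the Bruhat-Tits filtration on them is given by the valuation of $y$ \cite[\S1.15]{Tits2}. The parahoric subgroup at the origin of the standard apartment is generated by the Iwahori subgroup of the torus, the matrices above with $y$ integral, and their transposes. If $y$ is integral, so is $x$. It follows that $C_{v_0}$ contains this parahoric subgroup, and therefore an Iwahori subgroup. Proposition \ref{general} applies.
\qed

\section{Cusps}\label{cusps}

In this section $G$, $k$ and $\Gamma$ are as in Theorem \ref{th2}, except that we make no assumption on the spectrum. In characteristic zero all lattices in $G$ are uniform, so $k$ has positive characteristic. By the arithmeticity theorem \cite[Ch.IX]{Margulis}, \cite{Venkataramana}, there are a global function field $K$, a place $\infty$ with $K_\infty=k$, and an adjoint absolutely simple $K$-group $\bG$ with $\bG(k)=G$, such that $\Gamma$ is commensurable with $\bG(A)$. Here $A$ is the ring of elements of $K$ that are integral outside $\infty$. As $\Gamma$ is not uniform, $\bG$ is $K$-isotropic \cite{Harder}.

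We also have $\Gamma\subseteq\bG(K)$. Indeed, conjugation by an element of $\Gamma$ maps a Zariski dense subgroup of $\bG(K)$ into $\bG(K)$. It is therefore defined over $K$, and $\bG$ is adjoint.

\begin{prop}\label{contain}
Let $\bP$ be a proper parabolic $K$-subgroup of $\bG$, and let $P=\bP(k)$. Then $\Ind_P^G1$ is weakly contained in $L^2(\Gamma\backslash G)$.
\end{prop}

\begin{proof}
Choose a $K$-cocharacter $\lambda$ of $\bG$ whose centralizer is a Levi subgroup $\mathbf{M}$ of $\bP$, and whose positive weight spaces in the Lie algebra $\mathfrak{g}$ span the Lie algebra $\mathfrak{u}$ of the unipotent radical $\mathbf{U}$. Let $M$ and $U$ be the groups of $k$-points, and let $b=\lambda(x)$ for some $x\in k$ with $|x|>1$. The space of closed subgroups of $G$ is compact in the Chabauty topology, so the groups $b^{-n}\Gamma b^n$ converge, along a subsequence, to a closed subgroup $\Delta$. We claim that
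\begin{equation}\label{between}
(\Gamma\cap M)U\subseteq\Delta\subseteq P.
\end{equation}

The element $b$ centralizes $M$, so $\Gamma\cap M\subseteq\Delta$. Since $\Gamma\cap U$ is cocompact in $U$, for any $u\in U$ we can write $b^nub^{-n}=\gamma_nu_n$, with $\gamma_n\in\Gamma\cap U$ and $u_n$ in a fixed compact subset of $U$. Then $b^{-n}u_nb^n\to1$, and therefore $b^{-n}\gamma_nb^n\to u$. This proves the first inclusion.

For the second one, let $V=\bigwedge^{\dim\mathfrak{u}}\mathfrak{g}$, and let $e\in V(K)$ span $\bigwedge^{\dim\mathfrak{u}}\mathfrak{u}$. The line $ke$ is the highest weight space of $\lambda$ in $V(k)$, and its stabilizer in $G$ is $P$. If $be=\beta e$, the operators $\beta^{-n}b^n$ converge to a projection onto $ke$. The orbit $\Gamma e$ lies in a finitely generated $A$-submodule of $V(K)$, so it is closed and discrete in $V(k)$. Now let $\delta\in\Delta$ be the limit of elements $\delta_n=b^{-n}\gamma_nb^n$ with $\gamma_n\in\Gamma$. The vectors
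$$\gamma_ne=\beta^{-n}b^n(\delta_ne)$$
converge to a point of $ke$. By discreteness, they lie in $ke$ for large $n$. Then $\gamma_n\in P$, so $\delta_n\in P$ and $\delta\in P$. The claim follows.

Let $M^1$ be the subgroup of $M$ on which all $K$-characters of $\mathbf{M}$ have absolute value one. By reduction theory, $\Gamma\cap M$ is a lattice in $M^1$, and $M/M^1$ is abelian. Hence the space $P/(\Gamma\cap M)U=M/(\Gamma\cap M)$ has a $P$-invariant mean. By (\ref{between}), so does $P/\Delta$. It follows that the trivial representation of $P$ is weakly contained in $\Ind_\Delta^P1$ \cite{Eymard}. By induction in stages, $\Ind_P^G1$ is weakly contained in $\Ind_\Delta^G1$.

Finally, induction is continuous with respect to the subgroup \cite[Th.4.2]{Fell}. Thus $\Ind_\Delta^G1$ is weakly contained in the sum of the representations $L^2(b^{-n}\Gamma b^n\backslash G)$, each of which is isomorphic to $L^2(\Gamma\backslash G)$.
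\end{proof}

\begin{lem}\label{nontemp}
Let $P$ be a proper parabolic subgroup of $G$ that is not minimal over $k$. Then $\Ind_P^G1$ has an irreducible spherical subrepresentation that is neither one-dimensional nor tempered.
\end{lem}

\begin{proof}
By the Iwasawa decomposition, the spherical vectors in the unitary representation $\Ind_P^G1$ form a line. They generate therefore an irreducible subrepresentation $\sigma$. If $\sigma$ were a character, Frobenius reciprocity would identify its restriction to $P$ with $\delta_P^{1/2}$, where $\delta_P$ is the modulus character. This is impossible, as $\delta_P$ is not unitary.

Let $P_0\subseteq P$ be a minimal parabolic subgroup, and let $M$ be a Levi subgroup of $P$ containing one of $P_0$. By induction in stages, $\sigma$ embeds into $\Ind_{P_0}^G\big(\delta_{P_0\cap M}^{-1/2}\big)$. Hence $-\rho_M$ is an exponent of its normalized Jacquet module, where $\rho_M$ is half the sum of the positive roots in $M$. We have $\rho_M\neq0$ because $P\neq P_0$. By Casselman's criterion, the real exponents of a tempered representation are non-negative combinations of the simple roots \cite[Prop.III.2.2]{Waldspurger}. So $\sigma$ is not tempered.
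\end{proof}

\paragraph{Proof of Theorem \ref{th2}.}
By Proposition \ref{contain} and Lemma \ref{nontemp}, every proper parabolic $K$-subgroup of $\bG$ is minimal over $k$. In particular, none of them properly contains another, so $\bG$ has $K$-rank one. Furthermore, the Tits indices of $\bG$ over $K$ and over $k$ have the same set $\Omega$ of distinguished vertices. This set is a single orbit for the $*$-action of the Galois group of $K$, and it splits into at least two orbits over $k$. Therefore $\Omega$ has more than one element and contains no vertex fixed by all automorphisms of the Dynkin diagram. The diagram has type $A_n$, $D_n$ with $n\geq4$, or $E_6$.

In every index of type $D_n$ with $n\geq4$, or $E_6$, that occurs over a non-archimedean local field, the vertex $\alpha_2$ in Bourbaki's numbering is distinguished \cite[Table II]{Tits1}. This vertex is fixed by all automorphisms, so these types are excluded. Hence the type is $A_n$, and $\Omega$ consists of two symmetric vertices. They are exchanged over $K$ but not over $k$. Over $k$, the group is thus an inner form of rank two, i.e., $G\cong\PGL_3(D)$.

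If $D=k$, then $n=2$ and both vertices are distinguished over $K$. In this case $\bG$ is a quasi-split outer form of type $A_2$, which is the adjoint group of $H_3$ for a separable quadratic extension $E/K$.
\qed

\section{Examples}\label{exa}

\begin{ex}
Let $N=t+t^{-1}-1$, which takes the value $1$ at $t=1$ in every characteristic. The groups $\Gamma(N^j)$, for $j\geq0$, are normal subgroups of finite index in $\Gamma(1)$. Their intersection is trivial, since a matrix that is scalar modulo every power of $N$ is scalar. By Theorem \ref{th1}, the quotients $\Gamma(N^j)\backslash\B_3$ form a tower of non-compact Ramanujan complexes whose volumes tend to infinity. On each of them, the non-trivial spectrum of $A_1$ is contained in
$$\big\{q(z_1+z_2+z_3)\ \big|\ |z_1|=|z_2|=|z_3|=1,\ z_1z_2z_3=1\big\}.$$
The underlying weighted graph is $2(q^2+q+1)$-regular, and its non-trivial spectrum lies in $[-3q,6q]$.
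\end{ex}

\begin{ex}
Let $q$ be odd, and let $K=\F_q(t)$ and $E=K(\sqrt f)$, where $f$ is a monic square-free polynomial of positive even degree. The place at infinity splits in $E$, and every prime factor of $f$ ramifies. Proposition \ref{general} gives a non-uniform Ramanujan quotient of $\B_3$ for every level $C$ that contains an Iwahori subgroup at one of these factors. The level is arbitrary at all other places, including the remaining factors of $f$.
\end{ex}

\begin{ex}
Let $\Gamma$ be commensurable with $\PGL_3(\F_q[t])$. The stabilizer of a line is a rational parabolic subgroup that is not minimal over $k$. The representation in Lemma \ref{nontemp} has Satake parameter $\{q^{1/2},1,q^{-1/2}\}$, so the spectrum of $A_1$ contains $q^{3/2}+q+q^{1/2}>3q$. This point lies on the curve found in \cite{HK}.
\end{ex}

\begin{ex}
Replace $J_3$ by $J_d$, with $d\geq4$, in the definition of $\Gamma(N)$. Over $k$, the stabilizer of an isotropic line has diagonal blocks of sizes $1$, $d-2$ and $1$. By Proposition \ref{contain}, the Satake parameter
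$$\big\{1,\ q^{(d-3)/2},\ q^{(d-5)/2},\ \dots,\ q^{(3-d)/2},\ 1\big\}$$
belongs to the spectrum of the quotient, whatever the level. It lies on the unit circle only when $d=3$.
\end{ex}

\end{document}
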